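# The number and length of attractors in critical Kauffman networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kauffman's simulations suggested that a typical random Boolean network with $N$ nodes and two inputs per node has about $\sqrt N$ attractors, of length about $\sqrt N$. We prove that the typical number of attractors is $\exp(\Theta(N^{1/3}))$, and that with probability tending to one a random initial state reaches an attractor of length at least $N^{c\log N}$. The second bound is optimal up to the value of $c$. The longest attractor has length between $\exp((\frac1{18}-o(1))\log^2N)$ and $\exp(O(N^{1/3}))$ in probability, and both extremes occur with probability bounded away from zero. The mean number and mean length of attractors are exponential in $N$.

## 1. Introduction

In Kauffman's model [9], each of $N$ nodes chooses two inputs independently and uniformly at random, and one of the 16 Boolean functions of two variables uniformly at random. These choices are then fixed, and all nodes are updated synchronously. An *attractor* is a periodic orbit. We write

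- $A_N$ for the number of attractors,
- $L_N$ for the length of the attractor reached from a uniformly random initial state,
- $L_N^*$ for the length of the longest attractor.

Kauffman's simulations led to the belief that the medians of $A_N$ and $L_N$ are of order $\sqrt N$. Designed networks can be very different. Just and Malicki [7] constructed networks with at most two inputs per node, and no negations, in which most states reach an exponentially long attractor. We study whether long attractors are also generic when the network is random.

### Previous results

Łuczak and Cohen [10] proved an upper bound $2^{o(N)}$ on the typical length. Lynch [12] proved that $\mathbb E L_N$ is superpolynomial. For typical networks he obtained a polynomial bound: with probability tending to one, the average of the length over initial states is at least $N^c$ for some $c>0$. Samuelsson and Troein [15] showed that $\mathbb EA_N$ is superpolynomial. Results on means do not decide Kauffman's question, because rare networks can dominate the means.

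Bastolla and Parisi [1] argued from simulations that typical values should also be superpolynomial. Socolar and Kauffman [16] and Kaufman, Mihaljev and Drossel [8] found, numerically and by a diffusion approximation, that about $N^{2/3}$ nodes are not frozen and about $N^{1/3}$ are relevant. See also [14]. Sections 2 and 3 follow their structural picture.

Much more is known for networks with *one* input per node. There the mean number of attractors is exponential [4], and the longest attractor typically has length $\exp((\frac18+o(1))\log^2N)$ [2]. The authors of [2] describe higher connectivity as a long-standing problem.

### New results

Logarithms are natural, and *whp* means with probability tending to one.

**Theorem 1 (typical networks).**

(a) For every $\varepsilon>0$ there is $C$ such that, for large $N$, with probability at least $1-\varepsilon$,
$$e^{N^{1/3}/C}\le A_N\le e^{CN^{1/3}}\qquad\text{and}\qquad L_N^*\le e^{CN^{1/3}}.$$

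(b) There is $c>0$ such that $L_N\ge \exp(c\log^2N)$ whp.

(c) For every $\varepsilon>0$, $L_N^*\ge\exp((\frac1{18}-\varepsilon)\log^2N)$ whp.

Thus both square-root laws fail, as does every power law. In almost every network, almost every state reaches an attractor of superpolynomial length.

**Theorem 2 (both extremes occur).**

(a) There is $c>0$ such that, for every $\varepsilon>0$,
$$\liminf_{N\to\infty}\mathbb P\Big(L_N^*\le\exp\big((\tfrac1{18}+\varepsilon)\log^2N\big)\Big)\ge c .$$

(b) For every $\lambda>0$,
$$\liminf_{N\to\infty}\mathbb P\big(L_N^*\ge \exp(\lambda N^{1/3})\big)>0.$$

So the order $\log^2 N$ in Theorem 1(b) and the constant $1/18$ in Theorem 1(c) are optimal. Moreover, $\log L_N^*$ has no single typical order of magnitude.

**Theorem 3 (means).** There is $c>0$ such that $\mathbb EA_N\ge e^{cN}$ and $\mathbb EL_N\ge e^{cN}$ for large $N$.

Both quantities are at most $2^N$, so both means are $e^{\Theta(N)}$.

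Two main difficulties remain once the structure of the network is understood. First, the transient overwrites the initial contents of the feedback loops, so the state that remains on them is not uniformly random. Section 4 deals with this. Second, the components with several gates that occur with positive probability have long connections of uncontrolled lengths. Section 6 builds a counter that works for a positive proportion of all choices of these lengths. Its circular data tape is inspired by [7].

## 2. The setting and the frozen nodes

### Ensembles

We prove the theorems for a larger class of models. Each node has $K\ge2$ *slots*, which point to independent uniform nodes, its inputs. It also has an independent function with law $\mu$. The function and the inputs form the node's *rule*. We assume that $\mu$ is invariant under permuting the arguments, negating any argument, and negating the output.

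Fixing all but $j$ arguments gives a random function of $j$ variables. Its law $\mu_j$ does not depend on which arguments were fixed or on their values. Let $a_j$ be the probability that it is nonconstant, and put
$$\varphi(y)=\sum_{j=1}^K\binom Kj a_j\,y^j(1-y)^{K-j}.$$
This function is increasing on $[0,1]$. Let $\beta$ be the $\mu_2$-probability of the two parity functions. Let $\gamma$ be that of the eight functions obtained from AND by negations. We assume
$$Ka_1=1,\qquad \beta,\gamma>0,\qquad \varphi(y)<y\ \text{ for }0<y\le1. \tag{H}$$
The first condition is criticality. Kauffman's model has $\varphi(y)=y-y^2/8$ and satisfies (H).

The critical biased models with $K=3,4$ are also covered. In these, each truth-table entry is independently 1 with probability $p$, where $2Kp(1-p)=1$. Randomly exchanging the labels 0 and 1 at each node supplies the output symmetry. Here $a_j=1-p^{2^j}-(1-p)^{2^j}$, and $(y-\varphi(y))/y^2$ equals $\frac16-\frac{11}{648}y$ for $K=3$ and $\frac3{16}-\frac{127}{512}y+(0.1399\ldots)y^2$ for $K=4$. Both are positive on $[0,1]$.

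Theorem 1 also holds if repeated inputs or self-inputs are forbidden, since this conditions on an event of probability bounded away from zero.

Below, $c$ and $C$ are positive constants that may depend on $\mu$ and change from line to line. Checking the 16 functions gives $a_2=2a_1-\beta$. Hence
$$\varphi(y)=y-\kappa y^2+O(y^3),\qquad \kappa=\tbinom K2\beta .$$
By (H) we can fix $b>0$ with
$$by\le\varphi(y)\le y-by^2\qquad(0\le y\le1). \tag{1}$$

### Freezing

Write $x_v(t)$ for the state of node $v$ at time $t$. Define $\sigma_t(v)\in\{0,1,*\}$ as follows. Put $\sigma_0\equiv *$. To obtain $\sigma_{t+1}(v)$, fix each slot of $v$ whose input has $\sigma_t\ne*$ to that value. If the function of the remaining slots is constant, $\sigma_{t+1}(v)$ is that constant. Otherwise it is $*$.

By induction, a value 0 or 1 never changes once assigned. Let $\tau(v)$ be the time at which it is assigned. If $\tau(v)<\infty$, we call $v$ *frozen*. Then $x_v(t)$ equals the frozen value for all $t\ge\tau(v)$, whatever the initial state.

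Let $U$ be the set of nonfrozen nodes. Substituting the frozen values gives the *reduced network* on $U$. Its digraph has an arc $u\to v$ for each slot of $v\in U$ that points to $u\in U$. Its attractors correspond bijectively to those of the whole network, with the same lengths.

For a set $S$ of nodes, define $\sigma_t^S$ and $U^S$ in the same way, but keep the nodes of $S$ at $*$ forever. These objects do not depend on the rules of $S$.

**Lemma 4.** We have $S\subseteq U$ if and only if every function in $S$ remains nonconstant when the slots pointing outside $U^S$ are fixed to their $\sigma^S$-frozen values. In that case $\sigma_t=\sigma^S_t$ for all $t$.

*Proof.* Under either condition, induction on $t$ gives $\sigma_t=\sigma_t^S$. The other condition follows. ∎

**Lemma 5.**

(a) Given $U$ and the frozen values, the rules of the nodes in $U$ are independent. Each has its original law conditioned on its reduced function being nonconstant.

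(b) If $|S|=h$, $u\ge1$ and $bu^2\ge2hN$, then $\mathbb P(|U^S|\ge u)\le CN^2/u^3$.

(c) $N^{-2/3}|U|$ converges in law to $Y=\sup\{s\ge0:B(s)\ge\kappa s^2\}$, where $B$ is standard Brownian motion. Almost surely $0<Y<\infty$, and $\mathbb P(Y<\delta)>0$ for every $\delta>0$.

*Proof.* We use the one-at-a-time exposure familiar from epidemics and bootstrap percolation [6, 13]. Call a node outside $S$ *ready* if its function is constant once the slots pointing to processed nodes are fixed to their values. Repeatedly process the least unprocessed ready node. When there is none, the unprocessed set is $U^S$.

Reveal only which nodes become ready at each step, and their values. Any such history is an intersection of conditions on individual rules. For a node that is not yet ready, the only condition is that it is not yet ready. This proves (a).

When $u$ nodes are unprocessed, that condition has probability $\varphi(u/N)$. So in the next step the nonready nodes stay nonready independently, each with probability $\varphi((u-1)/N)/\varphi(u/N)$. Let $G(p)$ count how many of $N-h$ independent uniform variables on $[0,1]$ are at most $p$. It follows that
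$$|U^S|\ \overset{d}{=}\ \max\{u\le N:\ h+G(\varphi(u/N))\ge u\}. \tag{2}$$

For (b), suppose the inequality in (2) holds at some $u'\ge u$, and put $p'=\varphi(u'/N)$. By (1),
$$G(p')-Np'\ge bu'^2/N-h\ge bu'^2/(2N),$$
so $G(p')/p'-N\ge bu/2$. As $p$ decreases, $G(p)/p$ is a martingale with mean at most $N$. Its variance at $p=\varphi(u/N)$ is at most $N^2/(bu)$. Kolmogorov's inequality gives (b).

For (c), take $h=0$. The uniform points in an interval $[0,O(N^{-1/3})]$ are within total variation distance $o(1)$ of a Poisson process of rate $N$. By Donsker's theorem and the expansion of $\varphi$,
$$N^{-1/3}\big(G(\varphi(sN^{-1/3}))-sN^{2/3}\big)\ \Rightarrow\ B(s)-\kappa s^2$$
uniformly on compact intervals. Part (b) controls large $s$.

The variable $\sup_{s\ge\delta}(B(s)-\kappa s^2)$ is $B(\delta)$ plus an independent, almost surely finite variable. It therefore has no atom at zero and is negative with positive probability. With (2), this gives the convergence and $\mathbb P(Y<\delta)>0$. The laws of the iterated logarithm at zero and infinity give $0<Y<\infty$. ∎

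## 3. Relevant nodes and loops

A node of $U$ is *relevant* if it has a directed path to a cycle of the reduced digraph. The set $R$ of relevant nodes contains all its own reduced inputs, and $U\setminus R$ is acyclic. So restriction to $R$ is a length-preserving bijection on attractors, and
$$A_N\le 2^{|R|},\qquad L_N^*\le2^{|R|}. \tag{3}$$

A *loop* is a cycle whose nodes all have in-degree one in the reduced digraph. Each of its nodes copies or negates its predecessor. Distinct loops are disjoint. Let $\Lambda$ be the set of nodes on loops, and let $\Omega$ be the least common multiple of the loop lengths.

**Lemma 6.** Every state of a loop of length $\ell$ is periodic, with period dividing $2\ell$. If two states differ at exactly one node, at least one of them has period divisible by $\ell$.

*Proof.* Use the values $\pm1$. After relabelling values at some nodes, the dynamics is $F(z)=(\epsilon z_\ell,z_1,\dots,z_{\ell-1})$ with $\epsilon=\pm1$. Thus $F^{2\ell}$ is the identity.

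Put $\omega=e^{2\pi i/\ell}$ if $\epsilon=1$, and $\omega=e^{\pi i/\ell}$ otherwise. Then $\Phi(z)=\sum_j\omega^jz_j$ satisfies $\Phi(Fz)=\omega\Phi(z)$. If $\Phi(z)\neq0$, the period of $z$ is therefore divisible by $\ell$. Changing one coordinate changes $\Phi$. ∎

**Lemma 7.** Condition on $U$ and the frozen values. Put $n=|U|\ge1$, $y=n/N$ and $\theta=y\sqrt n$.

(a) $\mathbb E|R|=O(\sqrt n)$, uniformly for bounded $\theta$.

(b) If $\theta\le1$, then $\mathbb P(R\ne\Lambda)\le C\theta$.

(c) $\mathbb P(|\Lambda|<k)\le Kky+k^2/n$. Given $\Lambda$, the loops form a uniform permutation of $\Lambda$.

*Proof.* By Lemma 5(a), the reduced in-degrees are independent copies of a variable $d\in\{1,\dots,K\}$, and the inputs are independent and uniform in $U$. Moreover,
$$\pi:=\mathbb P(d=1)=y(1-y)^{K-1}/\varphi(y)\ge1-Ky .$$
Hence $\mathbb Ed\le1+Cy$ and $\mathbb E\,d(d-1)\le Cy$. Writing $(n)_\ell$ for the falling factorial, put
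$$w_\ell=(n)_\ell\, n^{-\ell}(\mathbb Ed)^\ell\le\exp\Big(-\frac{\ell(\ell-1)}{2n}+\frac{C\theta\ell}{\sqrt n}\Big).$$

(a) Every relevant node starts a path $v_1\to\dots\to v_\ell$ of distinct nodes with an arc $v_\ell\to v_j$ for some $j$. If $j>1$, this uses two slots of $v_j$. So $\mathbb E|R|\le\sum_\ell w_\ell(1+Cy\ell)=O(\sqrt n)$.

(b) The expected number of cycles through a node of in-degree at least two is at most $Cy\sum_\ell w_\ell\le C\theta$. If there is no such cycle, then $R=\Lambda$.

(c) The cycles of a given permutation of a given $k$-set are all loops with probability $(\pi/n)^k$. By inclusion–exclusion, a given set of $r$ nodes contains no loop with probability $1-r\pi/n$. Indeed, the sum of $(-1)^{\#\text{cycles}}$ over the permutations of any set of size at least two is zero.

This proves uniformity. With $q_k=(n)_k(\pi/n)^k$, it also gives
$$\mathbb P(|\Lambda|=k)=q_k\big(1-(n-k)\pi/n\big)=q_k-q_{k+1}.$$
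Hence $\mathbb P(|\Lambda|\ge k)=q_k\ge1-Kky-k^2/n$. ∎

**Proof of Theorems 1(a), 1(c) and 2(a).** Note that $\theta=(n/N^{2/3})^{3/2}$. By Lemmas 5(c) and 7, for every $\varepsilon>0$ there is $C$ such that, for large $N$, with probability at least $1-\varepsilon$,
$$N^{1/3}/C\le|\Lambda|\le|R|\le CN^{1/3}.$$
Erdős and Turán [3] proved that the logarithm of the order of a uniform permutation of $k$ points, divided by $\log^2k$, tends to $1/2$ in probability. Therefore
$$\log\Omega/\log^2N\to1/18\quad\text{in probability}. \tag{4}$$

Every orbit on $\Lambda$ is the restriction of an attractor. Lemma 6 thus gives $A_N\ge2^{|\Lambda|}/(2\Omega)$ and $L_N^*\ge\Omega$. Together with (3), this proves Theorem 1(a) and (c).

By Lemma 5(c), $\theta$ is less than any given positive constant with probability bounded away from zero. Hence Lemma 7(b) gives $\mathbb P(R=\Lambda)\ge c$. On this event $L_N^*\le2\Omega$, so (4) proves Theorem 2(a). ∎

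## 4. The attractor reached from a random state

Each node on a loop has $K-1$ other slots, which we call *side slots*. Their inputs, the *side inputs*, disturb the loop until they freeze. Call a loop of length $\ell$ *good* if

- all its side inputs freeze by time $\ell^2$, and
- its state at time $\ell^2$ has period divisible by $\ell$.

The length of every good loop divides $L_N$.

Lynch [12] studied loops of logarithmic length, whose neighbourhoods are trees, and perturbed them at a parity gate. We need loops of length a power of $N$. We reach them by reading only the part of the network needed to evaluate the side inputs.

### Estimates on a tree

Consider the infinite $K$-ary tree in which the inputs of a vertex are its children. Give the vertices independent functions of law $\mu$ and independent fair initial bits. The value of the root at time $t$ depends on the initial bits only through those at depth exactly $t$.

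Let $y_t=\mathbb P(\tau(\text{root})>t)$. Let $\eta_t$ be the probability that resampling the initial bits at depth $t$ changes the value of the root at time $t$. Then
$$y_t\le \frac1{bt},\qquad \eta_t\ge \frac ct\qquad(t\ge1). \tag{5}$$

For the first bound, $y_{t+1}=\varphi(y_t)$, so (1) gives $1/y_{t+1}\ge1/y_t+b$. For the second, $\eta_0=1/2$. Also $\eta_t\le1/2$, because the two values are independent and identically distributed given the functions. Considering the case in which exactly one child changes, we get
$$\eta_{t+1}\ge Ka_1\eta_t(1-\eta_t)^{K-1}=\eta_t(1-\eta_t)^{K-1}.$$
Hence $1/\eta_{t+1}\le1/\eta_t+C$.

In any network, the following procedure determines $\sigma_s(w)$ and $x_w(s)$ for all $s\le t$.

> **Eval**$(w,t)$. Read the rule and initial bit of $w$. For $s=1,\dots,t$ in turn, call Eval$(u,s-1)$ for every input $u$ of $w$, and compute $\sigma_s(w)$ and $x_w(s)$. Stop as soon as $\sigma_s(w)\ne*$.

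**Lemma 8.** There is $D\ge1$ such that, on the tree, Eval$(\text{root},t)$ reads at most $t^D$ distinct vertices in expectation, for all $t\ge2$.

*Proof.* Let $w_0,\dots,w_k$ be a path down from the root. If $w_k$ is read, there are nested calls Eval$(w_i,t_i)$ with $0\le t_{i+1}\le\min(t_i,\tau(w_i))-1$. Thus $k\le t$, and $\sigma_{k-i-1}(w_i)=*$ for all $i<k$.

Let $j=k-i-1\ge1$. Given the subtree at $w_{i+1}$, the probability that $\sigma_j(w_i)=*$ is at most $a_1+(K-1)y_{j-1}$. The second term bounds the probability that another child is not frozen by time $j-1$. Since $a_1=1/K$, the expected number of vertices read at depth $k\ge1$ is at most
$$K\prod_{j=0}^{k-2}(1+K^2y_j)\le Ck^C,$$
by (5). Sum over $k\le t$. ∎

### An ideal loop

An *ideal loop* is a cycle $v_1,\dots,v_\ell$ whose side slots are fed by the roots of independent trees. These roots freeze almost surely. The function at each $v_i$ has law $\mu$ conditioned to *transmit*, that is, to be nonconstant when the side slots take their frozen values. All initial bits are independent and fair. Let $\rho_\ell$ be the probability that the ideal loop is good.

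**Lemma 9.** $\rho_\ell\ge c$ for all large $\ell$.

*Proof.* Let $w_i$ be the first side input of $v_i$. Let $E_i$ be the event that:

- $\ell<\tau(w_i)\le\ell^2$;
- every other side input of the loop freezes by time $\ell$;
- with those other inputs frozen, $v_i$ computes a parity function of $v_{i-1}$ and $w_i$.

The events $E_i$ are disjoint and do not depend on the initial bits.

Make a second run in which the initial bits at depth $\ell$ below $w_i$ are resampled. Among all values of side inputs at all times, only $x_{w_i}(\ell)$ can change. Such a change implies $\tau(w_i)>\ell$. Parity functions always transmit, so (5) gives
$$\mathbb P\big(E_i,\ x_{w_i}(\ell)\text{ changes}\big)\ge(1-y_\ell)^{K\ell}\,\frac{\beta}{a_1}\,(\eta_\ell-y_{\ell^2})\ge\frac c\ell .$$

On this event, the two runs differ at exactly one node of the cycle at time $\ell+1$. Afterwards, at each step, each cycle node applies the same bijection to its predecessor in both runs. So they still differ at exactly one cycle node at time $\ell^2$. By Lemma 6, the loop is good in at least one run.

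Given the functions, the two runs have the same law. Hence $\mathbb P(E_i,\text{ good})\ge c/(2\ell)$. Sum over $i$. ∎

### Proof of Theorem 1(b)

Put $\alpha=1/(8D+4)$, and consider lengths in $I=[N^{\alpha/2},N^\alpha]$. A *candidate* is a cyclic sequence of distinct nodes, with one slot chosen at each node to point to its predecessor. There are $(N)_\ell K^\ell/\ell$ candidates of length $\ell$.

Take one candidate, or two disjoint candidates, with lengths $\ell_i\in I$ and node set $S$. We claim that, uniformly,
$$\mathbb P(\text{they are good loops})=(KN)^{-|S|}\Big(\prod_i\rho_{\ell_i}+o(1)\Big). \tag{6}$$

The chosen slots point correctly with probability $N^{-|S|}$. Condition on this, and sample everything except the functions in $S$. This determines $\sigma^S$. Now condition each function in $S$ to transmit when its side slots take their $\sigma^S$-frozen values, using 0 for inputs in $U^S$. This second conditioning has probability exactly $K^{-|S|}$, whatever was sampled before. In particular, it does not change the law of the earlier data.

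Call the resulting measure $\mathbb Q$. By Lemma 4, the left side of (6) equals $(KN)^{-|S|}\,\mathbb Q(\text{they are good loops})$.

Under $\mathbb Q$, reveal each side input $w$ of candidate $i$ and run Eval$(w,\ell_i^2)$. Declare a *collision* if a newly revealed slot points into $S$ or to a node already encountered. Until a collision, this exploration can be coupled exactly with the exploration of independent ideal loops.

By Lemma 8, the ideal exploration reads at most $2KN^{\alpha(2D+1)}=2KN^{1/4}$ vertices in expectation. So whp it reads at most $N^{1/3}$. The probability of a collision within that many reads is $O(N^{-1/3})$.

Without a collision, the exploration never enters $S$. It then determines the values and freezing status of the side inputs up to time $\ell_i^2$, and these agree with the ideal ones. If they all freeze in time, the functions in $S$ have the same conditional law as in the ideal loops. This proves (6).

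Let $X$ count the good loops with length in $I$. Distinct loops are disjoint, so (6) and Lemma 9 give
$$\mathbb EX=(1+o(1))\sum_{\ell\in I}\frac{\rho_\ell}\ell\ge c\log N,\qquad \mathbb EX(X-1)=(1+o(1))(\mathbb EX)^2 .$$
By Chebyshev's inequality, $X\ge \mathbb EX/2$ whp. Thus whp the product of the lengths of these loops is at least $\exp(c\log^2N)$.

It remains to pass from the product to the least common multiple. Let $Z_q$ count all loops with length divisible by $q$. Comparing exponents of primes shows that, for any collection of loops,
$$\log\frac{\text{product of lengths}}{\text{lcm of lengths}}\le\Delta:=\sum_{q\ge2}(Z_q-1)_+\log q .$$
Put $J=1+\log N$. Since the loops form a uniform permutation, $\mathbb EZ_q\le J/q$ and $\mathbb EZ_q(Z_q-1)\le J^2/q^2$. Hence
$$\mathbb E\Delta\le\sum_{q\ge2}\min(J/q,\,J^2/q^2)\log q=O(J\log^2J)=o(\log^2N).$$
Markov's inequality completes the proof. ∎

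## 5. Embedded circuits and the means

A *circuit* is a Boolean network with two kinds of nodes. A *wire* copies or negates one input. A *gate* has two inputs and depends on both.

An *embedding* of a circuit $H$ is an injection of its nodes into $U$ under which the reduced rules are those of $H$. We allow the slots to be reordered and the labels 0 and 1 to be exchanged at any nodes. After the freezing time, an embedded circuit evolves autonomously.

**Lemma 10.** Let $H$ have $h$ nodes, of which $g$ are gates. Let $\iota$ be a fixed injection of its nodes into the $N$ nodes of the network. Then
$$\mathbb P(\iota\text{ is an embedding})\le C^gN^{-h-g}.$$
If $H$ is connected, $h/N$ is at most a small constant, and $N$ is large, then
$$\mathbb P(\iota\text{ is an embedding})\ge c^{g+1}N^{-h-g}\exp\Big(-Ch\big(\sqrt{h/N}+N^{-1/3}\big)\Big).$$

*Proof.* Let $S$ be the image of $\iota$. Condition on the rules outside $S$, and put $z=|U^S|/N$. Fix a relabelled version of $H$. By Lemma 4, it occurs on $S$ exactly when each node of $S$ satisfies three conditions: it has the prescribed inputs in $S$, its other slots point outside $U^S$, and its restricted function is the prescribed one.

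These events are independent for different nodes. For a wire the probability is
$$K\cdot\frac1N\cdot(1-z)^{K-1}\cdot\frac{a_1}2=\frac{(1-z)^{K-1}}{2N}.$$
For a gate it lies between $c(1-z)^{K-2}N^{-2}$ and $K^2N^{-2}$, because $\beta,\gamma>0$. There are $2^h$ relabellings, which gives the upper bound.

Suppose $H$ is connected. Deleting the arcs into gates leaves at most $2g+1$ components. A relabelling that preserves all wire functions is constant on each component. So the relabellings give at least $2^{h-2g-1}$ different assignments of wire functions, and these give disjoint events. Finally, by Lemma 5(b), with probability at least $1/2$ we have $z\le C(\sqrt{h/N}+N^{-1/3})\le1/2$. The lower bound follows. ∎

**Proof of Theorem 3.** Suppose every node of $H$ has a directed path to one distinguished node. Then any network contains at most $N2^g$ embeddings of $H$: choose the image of that node and trace inputs backwards.

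There are $(N)_h\ge N^he^{-h^2/N}$ injections when $h\le N/2$. So if $h\le\varepsilon N$ for a small constant $\varepsilon$, and $g=O(\log N)$, Lemma 10 gives
$$\mathbb P(H\text{ embeds})\ge\exp\big(-C\sqrt\varepsilon\,h-o(N)\big). \tag{7}$$

First let $H$ be a loop of length $h=\lfloor\varepsilon N\rfloor$. If it embeds, then $A_N\ge2^h/(2h)$. For small $\varepsilon$, (7) gives $\mathbb EA_N\ge e^{cN}$.

For the length we use a circuit in which *every* attractor is long. Choose $m=2^k\in[\varepsilon N/4,\varepsilon N/2]$. Put $c_1(t+1)=\neg c_1(t)$ and, for $1\le i<k$,
$$s_i(t+1)=s_i(t)\oplus c_i(t),\qquad c_{i+1}(t+1)=s_i(t)\wedge c_i(t).$$
The node $c_{i+1}$ repeats every second 1 of $c_i$. So from any initial state, $c_k$ is eventually 1 exactly once every $m$ steps. Add the rules
$$q(t+1)=r(t)\wedge z(t),\qquad r(t+1)=q(t)\vee c_k(t),\qquad z(t+m)=z(t)\oplus r(t).$$
The last rule is realized by one gate followed by $m-1$ wires. The circuit has $m+O(\log m)$ nodes and $O(\log m)$ gates, and every node has a path to $z$.

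For a suitable late time origin, $r(jm)=1$ for all $j\ge0$, and
$$r(jm+2i+2)=r(jm+2i)\wedge z(jm+2i)\qquad(0\le i<m/2-1).$$
Thus $r$ is the carry in a binary addition. The number $\sum_{i<m/2}2^iz(jm+2i)$ increases by one modulo $2^{m/2}$ when $j$ increases by one. Hence every attractor has length divisible by $2^{m/2}$.

If this circuit embeds, then $L_N\ge2^{m/2}$ for every initial state. For small $\varepsilon$, (7) gives $\mathbb EL_N\ge e^{cN}$. ∎

**Remark.** Let $c$ be as in Theorem 3, and let $\mu'$ be any law with $\mu'\ge e^{-c/2}\mu$ pointwise. Changing measure shows that both means under $\mu'$ are at least $e^{cN/2}$. So the means are exponential in a whole neighbourhood of Kauffman's model. This includes part of the frozen phase, where Lynch [11] found typical lengths to be bounded.

## 6. A counter with uncontrolled delays

A *skeleton* is a strongly connected circuit in which every gate has exactly one outgoing arc, and every wire is a copy with exactly two outgoing arcs. We call these wires *forks*. Counting arcs shows that a skeleton with $g$ gates has $g$ forks and $3g$ arcs.

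Given positive integers $\mathbf m=(m_e)$, let $H(\mathbf m)$ be the circuit obtained by inserting $m_e-1$ copying wires into each arc $e$ of $H$.

**Proposition 11.** There are a skeleton $H$, with $g$ gates, and a constant $c>0$ with the following property. For every large $M$, there are at least $cM^{3g}$ vectors $\mathbf m\in\{M,\dots,2M\}^{3g}$ for which $H(\mathbf m)$ has an attractor of length at least $2^{M/2}$.

We cannot require two paths to have equal length, since that holds for a vanishing proportion of the vectors. Instead, all timing information is stored in the initial state.

*Proof.* **Step 1: a program.** Consider three circular binary tapes $T_1,T_2,T_3$, where the length $\ell_1$ of $T_1$ is even. In round $k=0,1,2,\dots$, let $T[r]$ denote cell $k+r$ of tape $T$. An *instruction* has the form
$$\text{if }T[r]=e\text{ then }T'[r']:=e', \tag{8}$$
where $T\ne T'$ and $e,e'\in\{0,1\}$. A *program* is a finite list of instructions, executed in order in every round.

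Two instructions copy a cell to another tape. Three instructions write the NAND of two cells to another tape. So a program can compute any fixed Boolean map, using boundedly many cells of $T_2$ and $T_3$ as scratch space.

In particular, it can simulate a finite automaton that reads and rewrites $T_1[0]$ in each round. An $s$-bit automaton state is read from $T_2[0],\dots,T_2[s-1]$. The new state is written to $T_2[1],\dots,T_2[s]$, where the next round will find it.

Put 1 in cell 0 of $T_1$ and 0 in its other even cells. Regard the odd cells as the digits of a binary number. The automaton stores the parity of its position and a carry bit. At an even cell it replaces the carry by $\text{carry}\vee\text{cell}$. At an odd cell it performs
$$(\text{cell},\text{carry}):=(\text{cell}\oplus\text{carry},\ \text{cell}\wedge\text{carry}).$$
Each sweep of $\ell_1$ rounds adds one modulo $2^{\ell_1/2}$. Fix a program for this automaton. It works for all sufficiently long tapes. Call its instructions *active*, and number them $1,\dots,J$.

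**Step 2: the skeleton.** Take six directed rings: three tapes and three *clocks*. For every ordered pair of distinct rings, add an *idle* instruction of the form (8) with that source and target. Idle instructions will never be executed. They serve only to make $H$ strongly connected.

For each instruction, active or idle, place two forks on each clock, one fork on the source ring, and one gate on the target ring. A tree of six gates takes the seven fork outputs. It outputs 1 exactly when the six clock bits are 1 and the source bit is $e$. Its output is the second input of the gate on the target ring. That gate outputs $e'$ if this signal is 1, and otherwise copies its predecessor on the ring. This defines a skeleton $H$.

In $H(\mathbf m)$, let the tapes have lengths $\ell_1,\ell_2,\ell_3$ and the clocks have lengths $p_1,p_2,p_3$. All lie between $M$ and $CM$. Number the nodes of each ring in the direction of flow. Call the bit at node $a$ at time $t$ *token* $t-a$, taken modulo the ring length. A token keeps its value unless a gate overwrites it.

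There are integers $u_{ji},u'_{ji},s_j,s'_j$, determined by $\mathbf m$, that describe instruction $j$ as follows. Say that it is *triggered* at time $t$ if the six clock bits that contribute to the signal at its target gate at that time are all 1. These bits are the tokens
$$t-u_{ji}\quad\text{and}\quad t-u'_{ji}\quad\text{of clock }i\qquad(i=1,2,3).$$
When triggered, the instruction tests token $t-s_j$ of its source. If the test succeeds, it overwrites token $t-s_j'$ of its target. The reading and writing take place within $O(M)$ steps of $t$. Put $d_{ji}=u_{ji}-u'_{ji}$.

**Step 3: admissible delays.** Call $\mathbf m$ *admissible* if:

1. the six ring lengths are pairwise coprime and $\ell_1$ is even;
2. for each $i$, the residues $\pm d_{ji}$ modulo $p_i$, over all instructions $j$ and both signs, are distinct.

Choose $\mathbf m$ uniformly at random. The six lengths are independent and asymptotically uniform modulo any fixed integer. The requirements of condition 1 at the primes $p\le p_0$ therefore hold with a limiting probability that is a product of positive factors $1-O(p^{-2})$. This product is bounded below independently of $p_0$. The probability that a larger prime divides two of the lengths is at most
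$$15\sum_{p_0<p\le CM}(1/p+1/M)^2=O(1/p_0+1/M).$$
So condition 1 holds with probability bounded away from zero.

Each $u_{ji}$ contains, with coefficient one, the length of the arc that leaves the ring at the corresponding fork. That length occurs in no other $u$ or $u'$, and in no ring length. Conditioning on all other lengths shows that each congruence forbidden by condition 2 has probability $O(1/M)$. Thus a positive proportion of the vectors are admissible.

**Step 4: scheduling.** Fix an admissible $\mathbf m$, and put $P=p_1p_2p_3\ge M^3$. Define cell $r$ of a tape to be its token $rP$. This is a bijection, because $P$ is coprime to the tape length.

Put $t_0=0$. We choose $t_1,\dots,t_J$ successively, subject to three requirements.

(i) If instruction $j$ is (8), and its source and target have lengths $\ell$ and $\ell'$, then
$$t_j-s_j\equiv rP\pmod{\ell},\qquad t_j-s_j'\equiv r'P\pmod{\ell'}.$$

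(ii) Let $\Pi_{ji}=\{t_j-u_{ji},\,t_j-u'_{ji}\}$ modulo $p_i$. For each $i$, no two elements taken from pairs with different indices $j$ differ by any of the residues in condition 2.

(iii) $M^2\le t_j-t_{j-1}\le CM^2$.

By the Chinese remainder theorem, (i) specifies a residue class modulo $\ell\ell'=O(M^2)$. Given the earlier times, (ii) forbids boundedly many residues of $t_j$ modulo each $p_i$. Since $\ell\ell'$ is coprime to each $p_i$, a bounded number of consecutive members of the class contains an allowed value. So (iii) can also be met. For large $M$ we have $t_J+M^2<P$.

On clock $i$, set exactly the tokens in $\bigcup_{j\le J}\Pi_{ji}$ to 1. Initialize the tapes as in Step 1. The nodes outside the rings form an acyclic network. Give them the values they would have if the rings had rotated without overwriting at all negative times.

Suppose the clocks have not yet been overwritten, and instruction $j'$ is triggered at time $t$. On clock $i$, the two tokens it reads are both 1 and their indices differ by $d_{j'i}$. By (ii), they form one pair $\Pi_{ji}$. By condition 2, $j=j'$ and $t\equiv t_j\pmod{p_i}$.

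By induction on time, no idle instruction is ever triggered, and the clocks are never overwritten. Active instruction $j$ is triggered exactly at the times $t_j+kP$ with $k\ge0$.

By (i), at time $t_j+kP$ it tests cell $k+r$ and writes to cell $k+r'$. By (iii), each instruction finishes before the next begins. So the circuit executes one round of the program every $P$ steps. At the times divisible by $\ell_1P$, the first ring cycles through $2^{\ell_1/2}$ different states. Hence the attractor has length at least $2^{M/2}$. ∎

**Proof of Theorem 2(b).** Take $M=\lceil3\lambda N^{1/3}\rceil$, so that $2^{M/2}\ge\exp(\lambda N^{1/3})$. Constants may now depend on $\lambda$. Let $X$ count the pairs $(\mathbf m,\iota)$ in which $\mathbf m$ is admissible and $\iota$ embeds $H(\mathbf m)$. If $X>0$, then $L_N^*\ge2^{M/2}$.

Each of these circuits has $h=O(N^{1/3})$ nodes. So $(N)_h\sim N^h$, and the exponential factor in Lemma 10 is bounded below. Hence
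$$\mathbb EX=\Theta(M^{3g}N^{-g})=\Theta(1).$$

The image of an embedding is strongly connected and contains all its own reduced inputs. Two images are therefore equal or disjoint.

A given image arises from at most $g2^g$ pairs $(\mathbf m,\iota)$. To see this, choose the image of one gate and the order of the inputs at each gate. Then trace each arc backwards to the next gate or fork. These nodes are recognizable from their degrees within the image, so this determines both $\mathbf m$ and $\iota$.

For disjoint images, apply the upper bound of Lemma 10 to the disjoint union of the two circuits. We obtain
$$\mathbb EX^2\le g2^g\,\mathbb EX+O(M^{6g}N^{-2g})=O(1).$$
Thus $\mathbb P(X>0)\ge(\mathbb EX)^2/\mathbb EX^2\ge c$. ∎

## 7. Open questions

We expect that Theorem 1(b) holds for every $c<1/18$, but our exploration gives a smaller constant. We do not know whether Theorem 2(b) holds for $L_N$, since the counter uses a special initial state. The median of $L_N$ is shown to lie between $N^{c\log N}$ and $\exp(CN^{1/3})$, and its position in this range remains open.

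The condition $\varphi(y)<y$ fails for some critical ensembles, such as the biased model with $K=5$. It also fails for the ensemble with equal proportions of AND and OR. These cases are not covered here. Neither is the chaotic phase, for which see the survey [5].
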